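\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE\bfseries Stable Einstein cones without smooth fillings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove global nonlinear counterparts of Kr\"oncke's stability theorems for cones over nonnegatively curved Einstein manifolds. Let $L$ be an Einstein product of two or more round spheres, or a projective space, of sufficiently large dimension. Then no smooth expanding gradient Ricci soliton comes out of the Ricci-flat cone over $L$, and $L$ is not the conformal infinity of any Poincar\'e--Einstein manifold. We also show that the order of the group at infinity of a nonflat Ricci-flat ALE manifold is at least a fixed positive power of the dimension. No symmetry, spin structure, special holonomy or topological condition is imposed on the filling.
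\end{abstract}

\section{Introduction}
Let $(L^n,g_L)$ be a closed connected manifold with $\ric=(n-1)g_L$. The Ricci-flat cone and the hyperbolic cone over $L$ are the Einstein metrics
\[
g_0=d\rho^2+\rho^2g_L,\qquad g_1=d\rho^2+\sinh^2(\rho)\,g_L
\]
on $(0,\infty)\times L$. Kr\"oncke \cite{Kro17} characterized their linear stability by an eigenvalue bound on $L$. He deduced that both are stable if $L$ has nonnegative sectional curvature and $n\geq9$. If $L$ is a product and $n\leq 8$, both are unstable \cite{HHS14,Kro17}.

A main reason to study this condition is a conjecture of Ilmanen, see \cite{HHS14}. It links the instability of a Ricci-flat cone to the failure of positive mass and to the existence of nontrivial Ricci flows out of the cone. The unstable cones over $S^p\times S^q$, $p+q\leq8$, do admit many smooth expanding solitons, by work of Angenent and Knopf \cite{AK22}. A similar multiplicity was observed in \cite{AUW19} among B\"ohm's Poincar\'e--Einstein metrics \cite{Boh99}.

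On the stable side one expects such fillings to be absent. Linear stability cannot show this, because a smooth manifold with the same end as the cone is not a small perturbation of it. For minimal hypersurfaces, the corresponding step leads from the stability of the Simons cone to the theorem of Bombieri, De Giorgi and Giusti \cite{BDG69}. For Einstein metrics, the obstructions known to us for null-bordant $L\neq S^n$ in high dimensions require the filling to be symmetric, K\"ahler or spin. Examples are the positive mass theorem for spin ALE manifolds \cite{Dah97} and the results of Gursky, Han and Stolz \cite{GH17,GHS21}, which exclude Poincar\'e--Einstein metrics with certain conformal infinities on a given spin manifold.

We prove nonexistence without any such assumption. The results hold for a class of nonnegatively curved links which we call \emph{admissible} (Definition \ref{tame}). There are absolute constants $n_0$ and $\alpha>0$ such that for $n\geq n_0$, this class contains
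\begin{itemize}
\item all Einstein products of two or more round spheres,
\item the complex and quaternionic projective spaces,
\item all spherical space forms $S^n/\Gamma$ with $1<|\Gamma|\leq n^{\alpha}$, including $\R P^n$.
\end{itemize}
For $\kappa\in\{0,1\}$ write $g_\kappa=d\rho^2+r^2g_L$, so that $r=\rho$ or $r=\sinh\rho$, and put
\[
c=\frac1r\frac{dr}{d\rho}=\sqrt{\kappa+r^{-2}}.
\]
A complete connected manifold $(M^{n+1},g)$ is \emph{asymptotic to $g_\kappa$ of order $\mu>0$} if the complement of a compact set can be identified with $(\rho_0,\infty)\times L$ so that $|\nabla^j(g-g_\kappa)|=O(c^jr^{-\mu})$ for all $j\geq0$. An expanding gradient soliton, $\ric+g=\nabla^2v$, \emph{comes out of the cone} if it is asymptotic to $g_0$ with $\nabla v=\rho\,\partial_\rho$ on the end. This is the usual gauge for asymptotically conical expanders, cf.\ \cite{CDS24}.

\begin{thm}\label{thmsoliton}
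If $L$ is admissible, no smooth complete expanding gradient Ricci soliton comes out of the Ricci-flat cone over $L$.
\end{thm}
\begin{thm}\label{thmPE}
If $L$ is admissible, $(L,[g_L])$ is not the conformal infinity of any Poincar\'e--Einstein manifold.
\end{thm}
\begin{thm}\label{thmAC}
If $L$ is admissible, no smooth complete manifold with $\ric\geq0$ is asymptotic of order $7$ to the Ricci-flat cone over $L$.
\end{thm}
All known Ricci-flat asymptotically locally Euclidean (ALE) manifolds have special holonomy. Whether there are others is a question going back to \cite{BKN89}. Theorem \ref{thmAC} gives a restriction which is independent of the holonomy.
\begin{thm}\label{thmALE}
A nonflat Ricci-flat ALE manifold of dimension $n+1>n_0$ with group $\Gamma$ at infinity satisfies $|\Gamma|>n^\alpha$.
\end{thm}
In particular, the Eguchi--Hanson space has no analogue with group $\mathbb{Z}_2$ in high dimensions. Calabi's metrics \cite{Cal79} have $|\Gamma|=(n+1)/2$, so no bound better than a linear one can hold. Together with the expanders of \cite{FIK03}, they also show that nonnegative curvature of $L$ alone is not sufficient. Some condition on the order is needed in Theorem \ref{thmAC} because of B\"ohm's Ricci-flat metrics on $\R^{p+1}\times S^q$ \cite{Boh99}.

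Theorem \ref{thmsoliton} is the uniqueness statement suggested by Ilmanen's conjecture for these cones, within the class of gradient solitons. We do not treat flows which are not self-similar (for such flows out of cones see \cite{DOS26}), nor the positive mass statement. Our $n_0$ is effective, but far larger than the linear threshold $9$.

The proofs construct a retraction of a large compact domain of $M$ onto its boundary, which is impossible. The main ingredient is a Schwarz lemma for a weighted harmonic map flow into the cone. It is sharp on the cone itself, and its curvature hypothesis is the one in Kr\"oncke's result. We run this flow on an outer region and couple it across a thin shell to a linear heat equation for maps into a Euclidean space containing $L$. The shell is then moved inwards until it disappears. In large dimensions, the errors created in the shell decay so quickly that a Lipschitz bound survives.

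The Schwarz lemma builds on the Bochner formula of Eells and Sampson \cite{ES64}, with nonparallel test vectors as in Andrews' maximum principle \cite{And07}. Preservation of Lipschitz bounds under harmonic map flow was used for scalar curvature rigidity by Lee and Tam \cite{LT22}. Our radial functions come from the constructions in \cite{Lee95,Qin03,BH23}.

Section \ref{section2} contains the differential inequalities. Theorems \ref{thmsoliton}--\ref{thmAC} are proved in Section \ref{section3}. In Section \ref{section4} we check admissibility of the links listed above and derive Theorem \ref{thmALE}, with applications to degenerations of compact Einstein manifolds.

Our Laplacian is $\Delta=\mathrm{tr}\,\nabla^2$, and $\tau(U)=\mathrm{tr}\,\nabla dU$ is the tension field of a map. For linear maps, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm. The letter $C$ denotes absolute constants. In particular, they do not depend on $n$, $L$ or $M$.

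\section{Harmonic maps into warped products}\label{section2}
The following notion allows us to treat the three theorems at once.
\begin{defn}
Let $(\kappa,\eps)\in\{(0,0),(0,1),(1,0)\}$. A \emph{filling} of $L$ is a complete connected manifold $(M^{n+1},g)$ with a smooth proper function $\rho:M\to(0,\infty)$ as follows. Regarding $r$ and $c$ as functions on $M$ and setting $\cL=\Delta+\eps r\nabla_{\nabla r}$, we require:
\begin{enumerate}
\item[(F1)] $\ric-\frac{\eps}{2}\nabla^2r^2\geq-(\kappa n+\eps)g$.
\item[(F2)] $\cL\rho=c\,(n+1-|\nabla\rho|^2)+\eps r$ and $|\nabla\rho|\leq1$.
\item[(F3)] Outside a compact set there is a map $\theta_0$ to $L$ such that $U_0=(\rho,\theta_0)$ is a diffeomorphism onto $((\rho_0,\infty)\times L,g_\kappa)$ with $|U_0^*g_\kappa-g|+c^{-1}|\nabla dU_0|=O(r^{-7})$.
\end{enumerate}
\end{defn}
Fix a filling. Note that $\min_Mr>0$, $dc/d\rho=-r^{-2}$ and $\eps cr=\eps$. By (F2), the function $y=\log r$ satisfies
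\begin{equation}\label{logr}
|\nabla y|\leq c,\qquad (n-1)c^2+\eps\leq\cL y\leq(n+1)c^2+\eps .
\end{equation}
We use the parabolic operator $\Box=r^2\cL-\partial_t$. For maps $\theta$ from open subsets of $M\times\R$ to $L$, we consider the flow
\begin{equation}\label{thetaflow}
r^{-2}\partial_t\theta=\tau(\theta)+2\,d\theta(\nabla y)+\eps r\,d\theta(\nabla r).
\end{equation}

\begin{lem}\label{schwarz}
Suppose that $L$ has nonnegative sectional curvature. Let $\theta$ solve \eqref{thetaflow} and regard $U=(\rho,\theta)$ as a map into the cone $g_\kappa$. Let $\Lambda\geq1$ be a smooth function with $\|dU\|\leq\Lambda$ near $(x_0,t_0)$ for $t\leq t_0$, and with equality at $(x_0,t_0)$. Then at this point,
\begin{equation}\label{schwarzineq}
r^{-2}\Box\Lambda+4c|\nabla\Lambda|\geq-(\Lambda-1)\left[(n+2)\Lambda(\Lambda+1)c^2+4\eps\right].
\end{equation}
\end{lem}
\begin{proof}
Let $\nu=\partial_\rho$ and $D=n+1-|dU|^2$. The $L$-component of $\tau(U)$ is $\tau(\theta)+2d\theta(\nabla y)$, and its radial component is $\Delta\rho-c(|dU|^2-|\nabla\rho|^2)$. Hence (F2) and \eqref{thetaflow} give
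\begin{equation}\label{Uflow}
\tau(U)+\eps r\,dU(\nabla r)-r^{-2}\partial_tU=(cD+\eps r)\nu .
\end{equation}
At $(x_0,t_0)$, choose orthonormal bases with $dU(e_j)=\lambda_jf_j$ and $\lambda=\lambda_1\geq\dots\geq\lambda_{n+1}\geq0$. Thus $\lambda=\Lambda$ at this point. Put
\[
\nu_j=\la\nu,f_j\ra,\qquad h^l_{ij}=\la\nabla dU(e_i,e_j),f_l\ra,\qquad \sigma=\sum_{j\geq2}(\lambda^2-\lambda_j^2).
\]
Then $\partial_j\rho=\lambda_j\nu_j$, and $p:=\partial_1y=c\lambda\nu_1$ satisfies $|p|\leq c$. Extend $e_1$ to a unit vector field $X$ on $M$, and $f_1$ to a unit vector field $Y$ along $U$, so that at the point
\begin{equation}\label{testfields}
\nabla_1X=0,\quad\nabla_1Y=0,\qquad\nabla_jX=p\,e_j,\quad\nabla_jY=c\nu_1\lambda_jf_j\quad(j\geq2).
\end{equation}
The function $F=\la dU(X),Y\ra$ touches $\Lambda$ from below. Therefore $\Box F\leq\Box\Lambda$ and $h^1_{11}=\partial_1F=\partial_1\Lambda$.

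The terms of $\cL F$ which contain derivatives of $X$ or $Y$ are
\[
2p\sum_{j\geq2}h^1_{jj}+2c\nu_1\sum_{j\geq2}\lambda_jh^j_{1j}
+\Big[2pc\nu_1\sum_{j\geq2}\lambda_j^2-\lambda np^2-\lambda c^2\nu_1^2\sum_{j\geq2}\lambda_j^2\Big],
\]
and the bracket equals $-\lambda c^2\nu_1^2\sigma$. Let $K_j$ be the sectional curvature of the cone on $f_1\wedge f_j$. We apply the Bochner formula, (F1) and \eqref{Uflow}, together with the identity
$r^{-2}\nabla_1\partial_tU=\nabla_1(r^{-2}\partial_tU)+2p\,r^{-2}\partial_tU$. This yields
\begin{equation}\label{bochner}
\begin{aligned}
r^{-2}\Box F\geq{}&\la\nabla_1((cD+\eps r)\nu),f_1\ra-(\kappa n+\eps)\lambda-\lambda\sum_{j\geq2}K_j\lambda_j^2-\lambda c^2\nu_1^2\sigma\\
&+2p\la\tau(U)-r^{-2}\partial_tU,f_1\ra-2p\,h^1_{11}+2c\nu_1\sum_{j\geq2}\lambda_jh^j_{1j}.
\end{aligned}
\end{equation}
On the cone, $\nabla_Z\nu=c(Z-\la Z,\nu\ra\nu)$. Using \eqref{Uflow} once more, we find
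\begin{align*}
\la\nabla_1((cD+\eps r)\nu),f_1\ra&=\eps\lambda+\lambda D\left(c^2(1-\nu_1^2)-r^{-2}\nu_1^2\right)-2c\nu_1\sum_{j\geq1}\lambda_jh^j_{1j},\\
2p\la\tau(U)-r^{-2}\partial_tU,f_1\ra&=2\lambda\nu_1^2\left(c^2D-\eps(\lambda^2-1)\right).
\end{align*}
Thus all second derivatives other than $h^1_{11}$ cancel in \eqref{bochner}.

The cone is Einstein, so $\sum_{j\geq2}K_j=-\kappa n$. Moreover,
\[
K_j=-\kappa+r^{-2}(K^L_j-1)(1-\nu_1^2-\nu_j^2)\geq-\kappa-r^{-2}(1-\nu_1^2),
\]
where $K_j^L\geq0$ is a sectional curvature of $L$. Consequently,
\[
-\sum_{j\geq2}K_j\lambda_j^2\geq\kappa n\lambda^2-\left(\kappa+r^{-2}(1-\nu_1^2)\right)\sigma .
\]
Since $c^2=\kappa+r^{-2}$, these formulas combine to
\[
r^{-2}\Box F\geq\lambda(c^2+\kappa\nu_1^2)(D-\sigma)+\lambda(\lambda^2-1)(\kappa n-2\eps\nu_1^2)-4p\,\partial_1\Lambda .
\]
Now $D-\sigma=-(n+1)(\lambda^2-1)$, so the smaller singular values have dropped out. Finally, $(n+1)(c^2+\kappa\nu_1^2)-\kappa n\leq(n+2)c^2$, and $\lambda|\nu_1|\leq1$ gives $2\nu_1^2\lambda(\lambda^2-1)\leq4(\lambda-1)$. This proves \eqref{schwarzineq}.
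\end{proof}

For maps into a Euclidean space $E$, a cruder estimate suffices. We write $u_j=du(e_j)$ and $u_{ij}=\nabla^2u(e_i,e_j)$.
\begin{lem}\label{euclid}
Let $u$ be a smooth time-dependent map into $E$ and let $W=r^{-2}\Box u$. At a given point, choose an orthonormal basis with $|u_1|=\|du\|=:\lambda$, and put $p=\partial_1y$ and $S^2=\sum_j|u_{1j}|^2$. Then there is a smooth function $F\leq\|du\|^2$ near the point such that at the point, $F=\lambda^2$, $|\nabla F|\leq2\lambda S$ and
\begin{equation}\label{euclidineq}
r^{-2}\Box F\geq\tfrac12S^2-2\lambda\,|\partial_1W+2pW|-C(nc^2+\eps)\lambda^2.
\end{equation}
Furthermore,
\begin{equation}\label{hessrho}
\cL|\nabla\rho|^2\geq|\nabla^2\rho|^2-Cnc^2 .
\end{equation}
\end{lem}
\begin{proof}
Take $F=|du(X)|^2$ with $X$ as in \eqref{testfields}. We have $\la u_j,u_1\ra=0$ for $j\geq2$, which gives the gradient bound. As in the previous proof,
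\begin{align*}
\tfrac12r^{-2}\Box F\geq{}&\la\partial_1W+2p(W-\eps r\,du(\nabla r)-u_{11}),u_1\ra-(\kappa n+\eps+np^2)\lambda^2\\
&+|u_{11}|^2+\sum_{j\geq2}|u_{1j}+p\,u_j|^2 .
\end{align*}
The second line is at least $\frac12S^2-np^2\lambda^2$, and \eqref{euclidineq} follows from $|p|\leq c$ and the Young inequality. The Bochner formula, (F1) and (F2) give
$\frac12\cL|\nabla\rho|^2\geq|\nabla^2\rho|^2-2c|\nabla^2\rho|-(n+1)c^2$, which implies \eqref{hessrho}.
\end{proof}

To combine the two lemmas, we need a good embedding $\iota:L\to E$. It is not required to be isometric. Let $d$ be the distance to $\iota(L)$, and let $\Pi$ be the nearest point projection, regarded as a map into $(L,g_L)$. At a point $u$ of a tubular neighbourhood, write $w=w^\top+w^\perp$ for the splitting of $w\in E$ into its parts tangent and normal to $\iota(L)$ at $\iota\Pi(u)$. Define a symmetric bilinear map $Q_u$ with tangent values by
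\[
d\Pi\circ Q=\nabla d\Pi .
\]
The fibres of $\Pi$ are affine, so $Q(w^\perp,w^\perp)=0$. For linear maps $Y,Z:\R^{n+1}\to E$ and a bilinear map $b$, we abbreviate $b(Y,Z)=\sum_jb(Ye_j,Ze_j)$.

\begin{defn}\label{tame}
Let $k\geq2$ and $\delta=1/(k\sqrt n)$. We call $L$ \emph{$k$-tame} if it has an embedding for which $\Pi$ is well defined and smooth on $\{d<2\delta\}$ and the following holds on this set for all $w,Y,Z$:
\begin{enumerate}
\item[(T1)] $k^{-1}|w^\top|\leq|d\Pi(w)|\leq k|w^\top|$,
\item[(T2)] $\frac12\nabla^2(d^2)(Y,Y)\geq|Y^\perp|^2-kn\,d\,\|Y^\top\|^2$,
\item[(T3)] $|Q(Y,Z)|\leq k\sqrt n\,\|Y\||Z|$ and $|(\partial_wQ)(Y,Y)|\leq kn|w|\|Y\|^2$,
\item[(T4)] $|Q(Y^\top,Y^\top)|\leq k(1+nd)\|Y\|^2$.
\end{enumerate}
We call $L$ \emph{admissible} if it has nonnegative sectional curvature, is not the round sphere, and is $k$-tame for some $k$ with $n\geq k^{C_0}$. Here $C_0$ is the absolute constant of Proposition \ref{main}.
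\end{defn}

\section{Proof of the main results}\label{section3}
\begin{prop}\label{main}
There is an absolute constant $C_0$ with the following property. If $L$ has nonnegative sectional curvature, is $k$-tame and $n\geq k^{C_0}$, then $L$ has no filling.
\end{prop}
Suppose that $M$ is a filling. We use the assumption $n\geq k^{C_0}$ finitely many times, always in the form that $n$ exceeds a given quantity $k^C$.

\subsection{The flow}
Put
\[
\beta=\frac{n}{100},\qquad A=10^6k^3,\qquad K=C_1A,\qquad z_1=2\log(kK),\qquad\eta=\frac{1}{10}\min_Mr^5 .
\]
The absolute constant $C_1\geq1$ is fixed in Lemma \ref{lemIII}, along with an absolute constant $a\in(0,\frac1{10}]$. Note that $e^{z_1}\leq k^C$. For a large number $s_0$, let
\[
s(t)=s_0e^{-t/\beta},\qquad z=\beta\log\frac{r}{s(t)},\qquad B=\beta r^2(nc^2+\eps)=\beta\left(n+(\kappa n+\eps)r^2\right).
\]
The moving shell lies near $z=0$. Let $B_s$ be the value of $B$ at $r=s(t)$. By \eqref{logr} and $\partial_tz=1$,
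\begin{equation}\label{zest}
B\geq\frac{n^2}{100},\qquad r^2|\nabla z|^2\leq\beta^2c^2r^2\leq\frac{B}{100},\qquad\frac{9}{10}B\leq\Box z\leq\frac{11}{10}B .
\end{equation}
It follows that
\begin{equation}\label{barrier}
\Box e^{-lz}+4cr^2|\nabla e^{-lz}|\leq-\tfrac12Be^{-lz}\qquad\text{for }l=1,3 .
\end{equation}

Fix a smooth $\xi:\R\to[0,1]$ with $\xi=1$ on $(-\infty,-1]$ and $\xi=0$ on $[0,\infty)$. Set $\chi=1-\xi(z+z_1)$ and $\chi_1=1-\xi(z-1)$. Let $u_0:M\to E$ be a smooth map, independent of $s_0$, which equals $\iota\theta_0$ outside a compact set. Let $T$ be the time at which $s(T)=\min_M r$. For a large number $R\geq4s_0$ and $\Omega=\{r\leq R\}$, consider the semilinear system
\begin{equation}\label{flow}
\Box u=-\chi r^2\big(2\,du(\nabla y)+Q_u(du,du)\big)+\chi_1B\,\big(u-\iota\Pi(u)\big)
\end{equation}
on $\Omega\times[0,T]$, with $u=u_0$ at $t=0$ and on $\partial\Omega$. Here $Q_u$ and $u-\iota\Pi(u)$ are extended from $\{d\leq\delta\}$ to smooth compactly supported functions of $u\in E$. There is a solution for a short time. It is smooth for $t>0$, and $u$ and $du$ are continuous up to $t=0$. Where $\chi=1$ and $d(u)<\delta$, the map $\theta=\Pi(u)$ solves \eqref{thetaflow}, by the definition of $Q$. We write $U=(\rho,\theta)$ there.

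Let $f$ be smooth with $f(x)=x$ for $x\leq\delta$, constant for $x\geq\frac32\delta$, and with $0\leq f'\leq1$ and $|f''|\leq C/\delta$. Put $\psi=f(d(u))$. We show that the flow preserves the three inequalities
\begin{align}
\psi&<m:=AB_s^{-1/2}(1+e^{-3z})&&\text{on }\Omega,\tag{I}\\
\|dU\|&<\Lambda:=1+e^{-z}+\eta r^{-5}&&\text{on }\Omega\cap\{z\geq-z_1\},\tag{II}\\
G&:=\omega\|du\|^2+a|\nabla\rho|^2+a\frac{\psi^2}{m^2}<1&&\text{on }\Omega,\tag{III}
\end{align}
where $\omega=K^{-2}\xi(z)^2e^zr^2$. On $\{z\geq-z_1-1\}$, inequality (I) implies
\begin{equation}\label{intube}
d(u)\leq k^C/n<\delta,
\end{equation}
so that (II) makes sense.

We fix $s_0$ so large that all three inequalities hold at $t=0$. This is possible for the following reasons. As $s_0\to\infty$, we have $m\to\infty$ and $\omega\to0$ on compact sets, and $\{z\geq-z_1\}$ leaves every compact set. Outside a fixed compact set, $\psi=0$, $r\|du_0\|\leq2k$ and $\|dU_0\|<1+\eta r^{-5}$ by (F3).

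\subsection{The estimates}
Assume that (I)--(III) hold with weak inequalities on $[0,t_0]$, where $0<t_0\leq T$. We prove that they are strict at $t_0$. By (II), (III) and (T1),
\begin{equation}\label{dubounds}
r\|du^\top\|\leq k(2+e^{-z})\quad\text{if }z\geq-z_1,\qquad r\|du\|\leq Ke^{-z/2}\leq e^{-z}\quad\text{if }z\leq-z_1 .
\end{equation}
Let $\Box'=\Box+2\chi r^2\nabla_{\nabla y}$. Put $H=r^2|du^\perp|^2$ where $d(u)<\delta$, and $H=r^2|\nabla\psi|^2$ elsewhere. The function $\psi^2$ is smooth for $t>0$, and $r|\nabla\psi^2|\leq2\psi\sqrt H$.

\begin{lem}\label{lemI}
Inequality \textup{(I)} is strict at $t_0$. Moreover, there is an absolute constant $C_2$, independent of $a$ and $C_1$, such that
\begin{equation}\label{bernstein}
\Box(\psi^2/m^2)\geq H/m^2-C_2B .
\end{equation}
\end{lem}
\begin{proof}
Since $Q$ has tangent values, it does not contribute to $\Box\psi^2$. Where $d(u)<\delta$, we apply (T2) and \eqref{dubounds}. Where $d(u)\geq\delta$, we have $z<-z_1$ by \eqref{intube}. There we use \eqref{dubounds} and the bound $\nabla^2(f\circ d)(Y,Y)\geq-2kn\|Y\|^2$, which follows from (T2) and $|f''|\leq Ck\sqrt n$. In both cases,
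\[
\Box'\psi^2\geq2H+2\chi_1B\psi^2-20k^3n(1+e^{-2z})\psi .
\]
We have $B_s\leq B$ for $z\geq0$, and $B_s\leq(s/r)^2B\leq e^{-2z}B$ for $z\leq0$. Thus $n\leq10\sqrt B\leq10BB_s^{-1/2}\max(1,e^{-z})$. By the choice of $A$,
\begin{equation}\label{psiineq}
\Box'\psi^2\geq2H+2\chi_1B\psi^2-10^{-3}Bm\psi .
\end{equation}
As $B_s$ is nonincreasing in $t$, \eqref{barrier} shows that $\Box'm\leq0$ everywhere and that $\Box'm\leq-Bm/44$ for $z\leq1$. For $z\geq1$ we have $\chi_1=1$. A point with $\psi=m$ is interior, and \eqref{psiineq} gives $\Box'\psi\geq\chi_1Bm-10^{-3}Bm$ there. Hence $\Box'(\psi-m)>0$, which is impossible at a maximum.

By \eqref{zest}, $|\Box m^{-2}|\leq CBm^{-2}$, $r|\nabla m^{-2}|\leq C\sqrt B\,m^{-2}$ and $cr\leq\sqrt B$. Together with \eqref{psiineq} and $\psi\leq m$, this gives
$\Box(\psi^2/m^2)\geq2H/m^2-C\sqrt{BH}/m-CB$, and \eqref{bernstein} follows.
\end{proof}

\begin{lem}\label{lemII}
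If $R$ is sufficiently large, independently of $t_0$, then \textup{(II)} is strict at $t_0$.
\end{lem}
\begin{proof}
On $\{z=-z_1\}$, (T1) and \eqref{dubounds} give $\|dU\|\leq1+kKe^{z_1/2}=1+e^{z_1}<\Lambda$.

Next suppose that equality holds at a point with $z>-z_1$ and $r<R$. Write $\Lambda=1+w+w_0$, where $w=e^{-z}\leq k^C$ and $w_0=\eta r^{-5}\leq\frac1{10}$. By \eqref{barrier} and \eqref{logr},
\[
r^{-2}\Box\Lambda+4c|\nabla\Lambda|\leq-\tfrac{\beta}{2}(nc^2+\eps)w-5\left((n-10)c^2+\eps\right)w_0 .
\]
If $w\leq\frac1{10}$, the right hand side of \eqref{schwarzineq} is at least $-(w+w_0)(3(n+2)c^2+4\eps)$. If $w>\frac1{10}$, it is at least $-k^C(nc^2+\eps)w$. Both cases contradict Lemma \ref{schwarz}.

It remains to consider $\partial\Omega$. In this paragraph only, constants $b_i$ may depend on $M$, $L$, $s_0$ and $T$, but not on $R$ or $t_0$. Embed $L$ isometrically in some Euclidean space and let $\zeta=|\theta-\theta_0|$ on $\{2s_0\leq r\leq R\}$. On this set $r\|d\theta\|\leq2$, so by \eqref{thetaflow} the vector $\Box'\theta$ is bounded and normal to $L$ at $\theta$. By (F3), the same is true of $\Box'\theta_0$ at $\theta_0$, up to an error $O(Br^{-7})$. The normal components of $\theta-\theta_0$ at $\theta$ and at $\theta_0$ are $O(\zeta^2)$. Hence
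\[
\Box'\zeta\geq-b_1\zeta-b_1Br^{-7}\qquad\text{where }\zeta>0 .
\]
By \eqref{logr}, $\Box'r^{-7}\leq-\beta^{-1}Br^{-7}$. The function $\zeta$ is bounded, and it vanishes for $t=0$ and for $r=R$. The maximum principle therefore gives $\zeta\leq b_2e^{b_1t}(r^{-7}-R^{-7})$. Thus $\|d\theta-d\theta_0\|\leq b_3R^{-7}$ on $\partial\Omega$. Using (F3), we obtain $\|dU\|\leq1+b_4R^{-6}<1+\eta R^{-5}$ there if $R$ is large.
\end{proof}

\begin{lem}\label{lemIII}
For suitable absolute constants $a$ and $C_1$, inequality \textup{(III)} is strict at $t_0$.
\end{lem}
\begin{proof}
Suppose that $G=1$ at some point at time $t_0$, and use the notation of Lemma \ref{euclid}. Then $\frac45\leq\omega\lambda^2\leq1$. In particular $z<0$, so the point is interior and $\chi_1$ vanishes near it. Replace $\|du\|^2$ by $F$ in the definition of $G$. The new function is smooth and still has a maximum at the point, so $\Box G\leq0$.

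We first estimate the contribution of $W=-\chi(2du(\nabla y)+Q(du,du))$. It vanishes unless the point lies in $\Sigma=\{-z_1-1<z<0\}$. On $\Sigma$, \eqref{dubounds} gives $r^2\lambda^2\leq k^C+H$. Moreover,
\[
Q(du,du)=Q(du^\top,du^\top)+Q(du+du^\top,du^\perp),
\]
so (T3), (T4) and \eqref{intube} yield $|Q(du,du)|\leq k^C\lambda^2+2k\sqrt n\,\lambda|du^\perp|$. Using $|\nabla\chi|\leq C\beta c$, $|\nabla^2y|\leq c|\nabla^2\rho|+c^2$ and (T3), we get
\[
|\partial_1W+2pW|\leq C\beta c\big(c\lambda+|Q(du,du)|\big)+Cc\big(S+\lambda|\nabla^2\rho|\big)+2k\sqrt n\,\lambda S+kn\lambda^3 .
\]
We multiply by $2\omega r^2\lambda$ and use $\omega\lambda^2\leq1$, $\beta cr\leq\sqrt B$ and the Young inequality. The result is at most
\[
\tfrac14\omega r^2S^2+ar^2|\nabla^2\rho|^2+C(\beta+a^{-1})c^2r^2+k^C\sqrt{nB}\,\big(r\lambda+\sqrt H\big)+Ck^2n\,r^2\lambda^2 .
\]
Recall that $r^2(nc^2+\eps)=B/\beta$ and $n^2\leq100B$. Hence \eqref{euclidineq} and \eqref{hessrho} imply
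\begin{equation}\label{step1}
\omega\Box F+a\Box|\nabla\rho|^2\geq\tfrac14\omega r^2S^2-k^Cn^{-1/2}B\,(1+H\mathbf{1}_\Sigma).
\end{equation}

Next we estimate the derivatives of $\omega$. Since $|\nabla F|\leq2\lambda S$,
\begin{equation}\label{step2}
F\Box\omega+2r^2\la\nabla\omega,\nabla F\ra\geq-\tfrac14\omega r^2S^2+\lambda^2\left(\Box\omega-16r^2\omega^{-1}|\nabla\omega|^2\right).
\end{equation}
For $z\leq-1$ we have $\omega=K^{-2}e^{z+2y}$, and the last bracket is at least $\frac12B\omega$ by \eqref{zest}. On $\Sigma'=\{-1<z<0\}$ it is at least $\frac12B\omega-CK^{-2}Br^2$, and there $r^2\lambda^2\leq25k^2+H$ by \eqref{dubounds}. Adding \eqref{step1}, \eqref{step2} and $a$ times \eqref{bernstein}, we arrive at
\[
\frac{\Box G}{B}\geq\left[\frac25-aC_2-\frac{C_3k^2}{K^2}-\frac{k^C}{\sqrt n}\right]
+H\left[\frac{a}{Bm^2}-\frac{C_3}{K^2}\mathbf{1}_{\Sigma'}-\frac{k^C}{\sqrt n}\mathbf{1}_\Sigma\right],
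\]
where $C_3$ depends only on $\xi$.

Since $z<0$, we have $B\leq B_s$. Thus $Bm^2\leq500A^2$ on $\Sigma'$ and $Bm^2\leq k^C$ on $\Sigma$. First choose $a$ with $aC_2\leq\frac1{10}$, and then $C_1$ with $C_3/C_1^2\leq a/1000$. For $n\geq k^{C_0}$, the first bracket is now positive and the second is nonnegative. This contradicts $\Box G\leq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By the three lemmas, (I)--(III) hold as long as the solution exists in $[0,T]$. On the support of $\chi$ we have $Q(du,du)=Q(du+du^\perp,du^\top)$, and $du^\top$ is bounded by \eqref{dubounds}. So the right hand side of \eqref{flow} is bounded by a multiple of $1+|du|$. Linear parabolic $L^p$-theory bounds $u$ and $du$ in a H\"older norm, and the solution exists up to time $T$.

At that time $z\geq0$ on all of $\Omega$. By \eqref{intube}, $\Pi(u(\cdot,T))$ is a continuous map $\Omega\to L$. It restricts to the diffeomorphism $\theta_0:\partial\Omega\to L$. This is impossible, because the fundamental class of $\partial\Omega$ vanishes in $H_n(\Omega;\mathbb{Z}_2)$.
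\end{proof}

It remains to show that the manifolds in Theorems \ref{thmsoliton}--\ref{thmAC} would be fillings. Below, $\hat\rho$ and $\hat r$ denote the given cone coordinates on the end, and $\theta_0$ is the projection to $L$.

\subsection{Expanding solitons}
We prove Theorem \ref{thmsoliton}. Let $\ric+g=\nabla^2v$ with $\nabla v=\hat\rho\,\partial_{\hat\rho}$ on the end, and let $\phi_t$ be the dilation by $(2t)^{-1/2}$. The Ricci flow $2t\,\phi_t^*g$ converges to $g_0$ smoothly on compact subsets of the cone as $t\to0$. By the flow equation it is smooth up to $t=0$. As $g_0$ is Ricci-flat, all its time derivatives vanish at $t=0$. After rescaling, this says that $g$ is asymptotic to $g_0$ of every order.

Write $N=n+1$ and $\cL=\Delta+\nabla_{\nabla v}$, and let $\mathcal S$ be the scalar curvature. After adding a constant to $v$, the standard soliton identities read
\[
|\nabla v|^2+\mathcal S=2v,\qquad\cL v=N+2v,\qquad\cL\mathcal S=-2\mathcal S-2|\ric|^2\leq-2\mathcal S(1+\mathcal S/N).
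\]
In particular, $v-\hat\rho^2/2$ and its derivatives decay faster than any power.

We claim that $\mathcal S\geq0$, cf.\ \cite{Cha23}. Considering a negative minimum shows that $\mathcal S\geq-N$. So $V=v+N/2$ satisfies $|\nabla V|^2\leq2V$ and $\cL V=2V$, and $V>0$ by the strong maximum principle. For $\varphi=(V+N/4)^{-2}$ and $N>48$, we obtain on $\{\mathcal S<0\}$
\[
\frac{\cL\varphi}{\varphi}\leq-\Big(4-\frac{48}{N}\Big)\frac{V}{V+N/4}<-2\min\Big(1,\frac{2V}{N}\Big)\leq-2\Big(1+\frac{\mathcal S}{N}\Big)\leq\frac{\cL(-\mathcal S)}{-\mathcal S}.
\]
Thus $-\mathcal S/\varphi$ has no positive maximum. Since it tends to zero at infinity, the claim follows.

If $\mathcal S$ has a zero, then $\ric=0$ by the strong maximum principle and $\nabla^2v=g$. Then $M$ is Euclidean and $L$ is the round sphere, which is excluded. So $|\nabla v|^2<2v$, and $\rho=\sqrt{2v}$ makes $M$ a filling with $(\kappa,\eps)=(0,1)$. This contradicts Proposition \ref{main}.

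\subsection{The hyperbolic cone}
We prove Theorem \ref{thmPE}. Let $g$ be $C^2$ conformally compact with $\ric=-ng$ and conformal infinity $(L,[g_L])$. By \cite{CDLS05}, it has a polyhomogeneous expansion at the boundary. In the geodesic gauge of $g_L$, the terms of order less than $n$ are determined by $g_L$ \cite{FG12}, so they agree with those of $g_1$. In particular, $g$ is asymptotic to $g_1$ of order $7$.

The operator $\Delta-(n+1)$ is an isomorphism between the H\"older spaces with weight $\hat r^{-6}$, see \cite{Lee06}. Hence there is a solution of $\Delta v=(n+1)v$ with $v=\cosh\hat\rho+O(\hat r^{-6})$, with the same bound for the derivatives of the error. It is positive by the maximum principle. As in \cite{Lee95,Qin03}, the function $P=|\nabla v|^2-v^2+1$ tends to zero at infinity and satisfies $\Delta P=2|\nabla^2v-vg|^2$. If $P\equiv0$, then $M$ is hyperbolic space and $L$ is the round sphere. So $P<0$, and in particular $v>1$. Now $\rho=\operatorname{arcosh}v$ makes $M$ a filling with $(\kappa,\eps)=(1,0)$, a contradiction.

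\subsection{The Ricci-flat cone}
We prove Theorem \ref{thmAC}. On the end, $\Delta(\hat\rho^2/2)=n+1+O(\hat\rho^{-7})$. Since $5<n-1$, the Laplacian is an isomorphism from the H\"older space with weight $\hat\rho^{-5}$ to the one with weight $\hat\rho^{-7}$. So there is a solution of $\Delta v=n+1$ with $|\nabla^j(v-\hat\rho^2/2)|=O(\hat\rho^{-5-j})$. The function $P=|\nabla v|^2-2v$ tends to zero at infinity and satisfies $\Delta P\geq2|\nabla^2v-g|^2$. If $P\equiv0$, then $M$ is Euclidean, which is excluded. So $P<0$, and $\rho=\sqrt{2v}$ makes $M$ a filling with $(\kappa,\eps)=(0,0)$. This again contradicts Proposition \ref{main}.

\section{Examples}\label{section4}
All links listed in the introduction have nonnegative sectional curvature, so only tameness has to be checked.

\begin{prop}
Every Einstein product of round spheres is $k$-tame for an absolute constant $k$.
\end{prop}
\begin{proof}
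Let $L=\prod_iS^{p_i}(a_i)\subset\bigoplus_i\R^{p_i+1}$, where $p_i\geq2$ and
\[
a_i^2=\frac{p_i-1}{n-1}\geq\frac{p_i}{2n}\geq\frac1n .
\]
In this proof, subscripts denote components in the direct sum. If $k\geq4$, then $a_i/2\leq|u_i|\leq2a_i$ on $\{d<2\delta\}$. We have $\Pi(u)_i=a_i\hat u_i$ with $\hat u_i=u_i/|u_i|$, which gives (T1). From $d^2=\sum_i(|u_i|-a_i)^2$ we get
\[
\tfrac12\nabla^2(d^2)(Y,Y)=|Y^\perp|^2+\sum_i\frac{|u_i|-a_i}{|u_i|}|Y_i^\top|^2 .
\]
Since $|Y_i^\top|^2\leq p_i\|Y^\top\|^2$ and $\sum_ip_i^2/a_i^2\leq2n^2$, (T2) follows from the Cauchy--Schwarz inequality. Next,
\[
Q(w,w)_i=-2|u_i|^{-1}\la w_i,\hat u_i\ra\,w_i^\top,
\]
so the left hand side of (T4) vanishes.

For a unit vector $e\in E$, the bilinear forms $\la Q,e\ra$ and $\la\partial_wQ,e\ra$ are block diagonal. Their $i$-th blocks involve only inner products with $u_i$, $e_i$ and $w_i$, so they have rank at most three. The norms of these blocks are at most $C\sqrt n|e_i|$ and $Cn|e_i||w_i|$, respectively. Hence the first form has Hilbert--Schmidt norm at most $C\sqrt n$, and the second has trace norm at most $Cn|w|$. This proves (T3).
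\end{proof}

The other examples follow from a general criterion. Norms of multilinear maps are operator norms.
\begin{lem}\label{criterion}
Let $\ell\geq2$ and let $\iota:L\to E$ be an embedding such that
\begin{enumerate}
\item[\textup{(i)}] $\frac12|X|\leq|d\iota(X)|\leq2|X|$ for all $X\in TL$, and $\|(\nabla^2\iota)^\top\|\leq1/n$,
\item[\textup{(ii)}] $\|\nabla^j\iota\|\leq\ell$ for $j=2,3,4$,
\item[\textup{(iii)}] $\mathrm{dist}_L(x,x')\leq\ell\,|\iota(x)-\iota(x')|$ for all $x,x'\in L$.
\end{enumerate}
Then $L$ is $\ell^C$-tame.
\end{lem}
\begin{proof}
Suppose that $d(u)$ is less than a sufficiently high power of $1/\ell$. By (iii), any two nearest points of $u$ are joined by a geodesic of length at most $2\ell d(u)$. Along it, the Hessian $\iota^*g_E-\la u-\iota,\nabla^2\iota\ra$ of $\frac12|u-\iota|^2$ is at least $g_L/8$. So the nearest point is unique and depends smoothly on $u$.

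Differentiate the equation $\la u-\iota\Pi(u),d\iota\ra=0$. This shows that $d\Pi$ is the adjoint of $d\iota$ followed by the inverse of the above Hessian. Hence (T1) holds. It also shows that $d\iota\circ d\Pi$ vanishes on normal vectors and differs from the tangential projection by at most $\ell^Cd$. Since $\frac12\nabla^2(d^2)=\mathrm{id}-d\iota\circ d\Pi$, we obtain (T2).

Two further differentiations bound the second and third derivatives of $\Pi$ by $\ell^C$. No traces are taken, so the dimension does not enter. Thus $\|Q\|+\|\partial Q\|\leq\ell^C$, and (T3) follows by summing $n+1$ terms. Finally, $\Pi\circ\iota=\mathrm{id}$ gives $Q(d\iota(X),d\iota(X))=-(\nabla^2\iota(X,X))^\top$ along $\iota(L)$. Moving along the normal segment to $u$, we get $|Q_u(w,w)|\leq(4/n+\ell^Cd)|w|^2$ for tangent $w$. This implies (T4).
\end{proof}

\begin{prop}
The complex and quaternionic projective spaces are $k$-tame for an absolute constant $k$.
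\end{prop}
\begin{proof}
The metric $g_L$ differs by a bounded factor from the standard metric with curvature in $[1,4]$. A bounded multiple of the embedding $[x]\mapsto xx^*$ into the Hermitian matrices is isometric. It has parallel second fundamental form and maps geodesics to round circles whose radius is bounded above and below. So Lemma \ref{criterion} applies with an absolute constant $\ell$.
\end{proof}

\begin{prop}\label{spaceforms}
If $n\geq C$ and $1<|\Gamma|\leq n$, the space form $S^n/\Gamma$ is $(|\Gamma|\log n)^C$-tame.
\end{prop}
\begin{proof}
Let $N=|\Gamma|$ and $q=\lceil100N^2\log n\rceil\leq n^4$. For $x\in S^n$, put
\[
\Phi(x)=\Big(\frac{(x,1)}{\sqrt2}\Big)^{\otimes q},\qquad\iota(x)=\Big(\frac{2}{qN}\Big)^{1/2}\sum_{\gamma\in\Gamma}\Phi(\gamma x).
\]
Then $\iota$ descends to $S^n/\Gamma$, and
\begin{equation}\label{kernel}
\la\iota(x),\iota(x')\ra=\frac2q\sum_{\gamma\in\Gamma}\Big(\frac{1+\la x,\gamma x'\ra}{2}\Big)^q .
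\end{equation}
Each summand and its covariant derivatives up to order eight are bounded by $Cq^8$. If $\mathrm{dist}(x,\gamma x')\geq\pi/N$, they are bounded by $Cq^8e^{-2(q-8)/N^2}\leq n^{-100}$.

Since $\Gamma$ acts freely, every $\gamma\neq1$ moves every point by at least $2\pi/N$. Inner products of derivatives of $\iota$ are derivatives of \eqref{kernel} at $x'=x$. Up to errors of size $n^{-98}$, they therefore agree with those of $(2/q)^{1/2}\Phi$. The latter map is an isometric immersion of $S^n$, so its Hessian is normal. This gives (i) and (ii) of Lemma \ref{criterion} with $\ell=Cq^4$.

For (iii), choose lifts $x,x'$ which realize the distance $\vartheta$ in the quotient. If $\vartheta\leq1/(2\ell)$, Taylor's formula gives $|\iota(x)-\iota(x')|\geq\vartheta/4$. Otherwise we use that $\mathrm{dist}(x,\gamma x')\geq\pi/N$ for $\gamma\neq1$. By \eqref{kernel},
\[
|\iota(x)-\iota(x')|^2\geq\frac4q\Big(1-\cos^{2q}\frac\vartheta2\Big)-n^{-98}\geq\frac{4\vartheta^2}{\pi^2q}-n^{-98}\geq\frac{\vartheta^2}{4q}.
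\]
So $\iota$ is an embedding and Lemma \ref{criterion} applies.
\end{proof}

We now fix $\alpha>0$ small and $n_0$ large, with $n_0^\alpha\geq2$. The three propositions show that all links listed in the introduction are admissible.

\begin{proof}[Proof of Theorem \ref{thmALE}]
The manifold has one end by the splitting theorem, and $\Gamma$ is nontrivial by the Bishop--Gromov inequality. By \cite{BKN89}, a complete Ricci-flat $(n+1)$-manifold with Euclidean volume growth and curvature in $L^{(n+1)/2}$ is ALE of order at least $n$. If $|\Gamma|\leq n^\alpha$, then $S^n/\Gamma$ is admissible, and this contradicts Theorem \ref{thmAC}.
\end{proof}

As an application, we lower the volume threshold $\frac12$ in Anderson's smooth compactness criterion \cite{And90} to a number which tends to zero with the dimension. We also exclude a high-dimensional Kummer construction with bounded energy.
\begin{cor}
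Let $n\geq n_0$ and let $(M_i,g_i)$ be closed connected Einstein $(n+1)$-manifolds for which the Einstein constants and the integrals $\int|\mathrm{Rm}|^{(n+1)/2}\,dV$ are uniformly bounded.
\begin{enumerate}
\item[\textup{(a)}] If $\ric=ng_i$ and $\mathrm{vol}(M_i)\geq n^{-\alpha}\mathrm{vol}(S^{n+1})$, a subsequence converges smoothly up to diffeomorphisms.
\item[\textup{(b)}] The sequence does not converge in the Gromov--Hausdorff sense to a flat orbifold $T^{n+1}/\{\pm1\}$.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), suppose that the curvature is unbounded and rescale at points of maximal curvature. A subsequence converges to a complete nonflat Ricci-flat manifold with curvature in $L^{(n+1)/2}$. Its asymptotic volume ratio is at least $n^{-\alpha}$ by the Bishop--Gromov inequality. By \cite{BKN89} it is ALE with $|\Gamma|\leq n^\alpha$, contradicting Theorem \ref{thmALE}. So the curvature is bounded, and (a) follows from Myers' theorem and Cheeger--Gromov compactness.

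If the convergence in (b) took place, volume convergence \cite{Col97} would show that balls of a fixed small radius have at least $\frac12-o(1)$ times the Euclidean volume. The curvature would be unbounded because the limit is singular. The same rescaling would then produce a nonflat Ricci-flat ALE manifold with $|\Gamma|\leq2$, which is impossible.
\end{proof}

\end{document}
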